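\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{conjecture}{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TQ}{\mathcal{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Hom}{\mathrm{Hom}}

\title[TQFT and the Cappell--Shaneson Spheres]{Topological Quantum Field Theory Does Not Detect the Cappell--Shaneson Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study invariants of smooth 4-manifolds whose gluing pairing along a 3-manifold has finite rank. They include the partition function of every finite dimensional TQFT, semisimple or not, graded or not, in any characteristic. We prove that no such invariant distinguishes a Cappell--Shaneson sphere from the standard 4-sphere. The arithmetic step is a proof of Gompf's conjecture on Cappell--Shaneson matrices modulo every integer. We also prove that the value of such an invariant on a homotopy sphere obtained by surgery on circles in a spin 4-manifold does not depend on the circles. In particular, no TQFT detects the homotopy sphere of a balanced presentation of the trivial group.
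\end{abstract}

\maketitle

\section{Introduction}

In this paper we study whether a topological quantum field theory (TQFT) can recognize a counterexample to the smooth 4-dimensional Poincar\'e conjecture. We settle this question, in the negative, for two of the three classical sources of potential counterexamples: the Cappell--Shaneson spheres, and the spheres built from presentations of the trivial group. We do not settle it for the third source, the Gluck twists, or for arbitrary homotopy spheres.

The two main results are Theorems~\ref{Thm: CS} and~\ref{Thm: circles}. Their consequence for TQFT is Theorem~\ref{Thm: TQFT}: the connected sum with one of these spheres does not change the morphism assigned to any cobordism. The TQFT is only required to satisfy Atiyah's axioms \cite{Ati88}.

Cappell and Shaneson \cite{CS76} associated two homotopy 4-spheres to every matrix $A\in\SL_3(\Z)$ with $\det(A-I)=1$. The two spheres of the simplest matrix are standard, by work of Akbulut and Kirby \cite{AK79,AK85} and Gompf \cite{Gom91}. Aitchison and Rubinstein \cite{AR84} and Akbulut \cite{Akb10} treated an infinite family. Gompf \cite{Gom10} found a move on matrices which preserves the pair of spheres, and conjectured that this move and conjugation connect all the matrices. Kim and Yamada \cite{KY23} verified his conjecture for traces between $-64$ and $69$, and Iwaki \cite{Iwa24} added further families. To our knowledge, it is not known whether all these spheres are standard. Freedman, Gompf, Morrison and Walker \cite{FGMW10} tested some of them with Khovanov homology.

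A balanced presentation of the trivial group defines a contractible 5-manifold, whose boundary is a homotopy 4-sphere. This sphere is standard when the presentation can be trivialized by the moves of Andrews and Curtis \cite{AC65}. The general case is likewise unresolved, as far as we know.

The limitations of 4-dimensional TQFT have been studied under assumptions of positivity or semisimplicity. Freedman, Kitaev, Nayak, Slingerland, Walker and Wang \cite{FKN05} found null vectors in the universal pairing, and deduced that unitary theories do not distinguish $h$-cobordant simply connected manifolds. Reutter \cite{Reu23} proved that semisimple theories do not distinguish stably diffeomorphic manifolds; see also \cite{RS22}. These results cover all homotopy spheres. They leave open the non-semisimple theories, in which the class of $S^2\times S^2$ may be nilpotent, so that a stabilization cannot be cancelled.

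We make no assumption of this kind. We work with a function $Z$ on closed 4-manifolds, subject to two conditions:
\begin{enumerate}
\item (DI) diffeomorphism invariance;
\item (FR) finite rank.
\end{enumerate}
Condition (FR) says that the pairing defined by gluing along a 3-manifold $Y$ has a finitely generated quotient by its null vectors. This quotient is the universal construction of Blanchet, Habegger, Masbaum and Vogel \cite{BHMV95}. For all the Cappell--Shaneson spheres together, we need (FR) along the single 3-manifold $T^3\#T^3$.

Condition (FR) forces any difference between two gluings to be visible in a finite quotient of a group of mapping classes. This is a form of Mal'cev's theorem on linear groups \cite{Mal40}. Finite quotients have been used against TQFT before, by Funar \cite{Fun13} for torus bundles in dimension three, and by Gripaios and Randal-Williams \cite{GR26} for homotopy spheres of higher dimension which bound parallelizable manifolds. In our case the spheres are not identified by the finite quotients alone. For instance, the trace of $A$ survives in the congruence quotients. The point is that the known diffeomorphisms, which may not suffice over $\Z$, do suffice in every finite quotient.

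In \S\ref{Sec: Finite Rank}, we define invariants of finite rank and construct their finite quotients.

In \S\ref{Sec: Matrices}, we prove Gompf's conjecture modulo every integer, in Theorem~\ref{Thm: Gompf mod N}. In \S\ref{Sec: Spheres}, we combine it with the congruence subgroup property of $\SL_3(\Z)$ to treat the Cappell--Shaneson spheres.

In \S\ref{Sec: Circles}, we study surgery on circles. The role of Theorem~\ref{Thm: Gompf mod N} is played there by the finitary Andrews--Curtis theorem of Borovik, Lubotzky and Myasnikov \cite{BLM05}.

In \S\ref{Sec: TQFT}, we return to TQFT and state the problem that remains.

\section{Invariants of Finite Rank}\label{Sec: Finite Rank}

All manifolds are smooth, compact and oriented. We write $\overline{W}$ for $W$ with the opposite orientation. We fix a commutative ring $R$ and an $R$-module $E$. The case where $E=R$ is a field already contains the main examples.

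\subsection{Gluing Pairings}

\begin{definition}
An invariant is a function $Z$ from closed connected 4-manifolds to $E$ which satisfies (DI): it takes the same value on two manifolds related by an orientation preserving diffeomorphism.
\end{definition}

\begin{definition}
Suppose $Y$ is a closed connected 3-manifold. A filling of $Y$ is a connected 4-manifold $W$ together with an orientation preserving diffeomorphism $\iota:\partial W\to Y$. For two fillings we define
$$\langle W,W'\rangle:=Z(W\cup_Y\overline{W'}).$$
We extend this linearly in the first variable to the free $R$-module on the diffeomorphism classes of fillings.
\end{definition}

\begin{definition}
An element $v$ of this free module is a null vector, if $\langle v,W'\rangle=0$ for every filling $W'$. We denote the quotient by the null vectors by $V(Y)$. We say that $Z$ has finite rank along $Y$, if $V(Y)$ is a finitely generated $R$-module. We say that $Z$ has finite rank (FR), if this holds for every $Y$.
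\end{definition}

When $E=R$ is a field, the dimension of $V(Y)$ is the rank of the matrix $\langle W,W'\rangle$.

\begin{notation}
Let $\Mod(Y)$ be the group of isotopy classes of orientation preserving diffeomorphisms of $Y$. For a diffeomorphism $g$ and a filling $W=(W,\iota)$, we write $gW:=(W,g\iota)$.
\end{notation}

We have $\langle gW,gW'\rangle=\langle W,W'\rangle$, so $g$ preserves the null vectors. Isotopic gluing maps give diffeomorphic manifolds. Therefore $\Mod(Y)$ acts linearly on $V(Y)$.

\begin{proposition}\label{Prop: TQFT finite rank}
Suppose $R$ is Noetherian and $\TQ$ is a symmetric monoidal functor from the oriented 4-dimensional cobordism category to an $R$-linear symmetric monoidal category. Suppose $\Hom(\mathbf{1},\TQ(Y))$ is finitely generated for every $Y$. Then
$$Z(X):=\TQ(X\setminus\mathring{D}^4)\in E:=\Hom(\mathbf{1},\TQ(S^3))$$
is an invariant of finite rank.
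\end{proposition}

\begin{proof}
Any two orientation preserving embeddings of $D^4$ in $X$ are ambient isotopic, so $Z$ is well defined. We may remove the disc from $W'$. Then
$$\langle W,W'\rangle=\TQ(\overline{W'}\setminus\mathring{D}^4)\circ\TQ(W).$$
So the kernel of the linear map $W\mapsto\TQ(W)$ consists of null vectors. Thus $V(Y)$ is a quotient of a submodule of $\Hom(\mathbf{1},\TQ(Y))$.
\end{proof}

\subsection{Finite Quotients}

\begin{lemma}\label{Lem: finite quotient}
Suppose $Z$ has finite rank along $Y$, and $\Gamma$ is a finitely generated group with a homomorphism to $\Mod(Y)$. Fix two fillings $W,W'$ and put $h(g):=\langle gW,W'\rangle$ for $g\in\Gamma$. Suppose $h(g_0)\neq h(g_1)$. Then there are a map $\pi$ from $h(\Gamma)$ to a finite set and a normal subgroup $\Lambda\subseteq\Gamma$ of finite index, such that
\begin{enumerate}
\item $\pi(h(g))$ depends only on the coset $g\Lambda$;
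\item $\pi(h(g_0))\neq\pi(h(g_1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take generators $v_1,\ldots,v_r$ of $V(Y)$, where $v_1$ is the class of $W$. Take a finite generating set of $\Gamma$ closed under inverses. For each generator $s$, write $sv_i=\sum_jc_{sij}v_j$ with $c_{sij}\in R$. Let $R_0$ be the subring generated by the coefficients $c_{sij}$. Then $V_0:=\sum_iR_0v_i$ is invariant under $\Gamma$. Its image $E_0\subseteq E$ under $\langle\,\cdot\,,W'\rangle$ is a finitely generated $R_0$-module containing $h(\Gamma)$.

Put $e:=h(g_0)-h(g_1)$, and take a maximal ideal $\mathfrak{m}$ of $R_0$ containing the annihilator of $e$. Then $e$ is non-zero in the localization of $E_0$ at $\mathfrak{m}$. The ring $R_0$ is Noetherian, so Krull's intersection theorem gives an integer $j$ with $e\notin\mathfrak{m}^jE_0$.

A field which is finitely generated as a ring is finite. Hence $R_0/\mathfrak{m}^j$ is finite, and so are $V_0/\mathfrak{m}^jV_0$ and $E_0/\mathfrak{m}^jE_0$. We take $\Lambda$ to be the kernel of the action of $\Gamma$ on $V_0/\mathfrak{m}^jV_0$, and $\pi$ to be the reduction modulo $\mathfrak{m}^jE_0$.
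\end{proof}

\begin{remark}
The function $\pi\circ h$ has two kinds of invariance. It is constant on the cosets of $\Lambda$. It also depends only on the diffeomorphism type of the glued manifold, since $h$ does. The proofs below alternate between the two.
\end{remark}

\section{Cappell--Shaneson Matrices}\label{Sec: Matrices}

\subsection{Standard Forms}

\begin{definition}
A CS matrix over a commutative ring is a $3\times3$ matrix $A$ with $\det A=\det(A-I)=1$. It is in standard form, if
$$A=\begin{pmatrix}0&a&b\\0&c&d\\1&e&f\end{pmatrix}.$$
\end{definition}

For a matrix of this shape, the two determinant conditions are
\begin{align}
ad-bc&=1,\label{Equ: det 1}\\
(a+e)d-(b+f-1)(c-1)&=1.\label{Equ: det 2}
\end{align}
A CS matrix of trace $n$ has the characteristic polynomial
$$\chi_n(x)=x^3-nx^2+(n-1)x-1.$$

\begin{notation}
We put
$$A_0:=\begin{pmatrix}0&1&0\\0&1&1\\1&0&1\end{pmatrix},\qquad
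\Delta:=\begin{pmatrix}1&-1&0\\0&1&0\\0&1&1\end{pmatrix}.$$
\end{notation}

The matrix $A_0$ is a CS matrix of trace $2$. For $A$ in standard form,
\begin{align}\label{Equ: move}
\Delta^kA=\begin{pmatrix}0&a-kc&b-kd\\0&c&d\\1&e+kc&f+kd\end{pmatrix}.
\end{align}
The left sides of Equ.~\ref{Equ: det 1} and~\ref{Equ: det 2} are unchanged. So $\Delta^kA$ is again a CS matrix in standard form.

We recall the following result of Aitchison and Rubinstein \cite{AR84}; see also \S3 of \cite{Gom10}.

\begin{theorem}\label{Thm: standard form}
Every CS matrix over $\Z$ is conjugate in $\SL_3(\Z)$ to one in standard form.
\end{theorem}

Here conjugacy in $\SL_3(\Z)$ and in $\GL_3(\Z)$ agree, because $-I$ is central and has determinant $-1$.

\begin{definition}
Two CS matrices over $\Z/N$ are Gompf equivalent, if they are connected by a finite sequence of the following moves:
\begin{enumerate}
\item conjugation by an element of $\SL_3(\Z/N)$;
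\item replacing a CS matrix $X$ in standard form by $\Delta^kX$, for some $k\in\Z$.
\end{enumerate}
\end{definition}

\subsection{Integral Lifts}

The second move has a topological meaning only over $\Z$. The next lemma shows that every instance of it over $\Z/N$ comes from one over $\Z$.

\begin{lemma}\label{Lem: lift}
Every CS matrix in standard form over $\Z/N$ is the reduction of a CS matrix in standard form over $\Z$.
\end{lemma}

\begin{proof}
Lift $c$ to an integer different from $0$ and $1$. A prime dividing both $N$ and $c(c-1)$ cannot divide a lift of $d$, by Equ.~\ref{Equ: det 1} and~\ref{Equ: det 2}. By the Chinese remainder theorem, we can therefore lift $d$ to an integer coprime to $c(c-1)$.

Suppose $x,y$ are coprime integers and $\alpha x-\beta y=1+Nm$. Write $m=sx-ty$. Then $(\alpha-Ns)x-(\beta-Nt)y=1$. So every solution of $\alpha x-\beta y=1$ modulo $N$ lifts to an integer solution.

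Applying this to $(x,y)=(d,c)$, we lift $(a,b)$ to a solution of Equ.~\ref{Equ: det 1}. Applying it to $(x,y)=(d,c-1)$, we lift $(a+e,b+f-1)$ to a solution of Equ.~\ref{Equ: det 2}. This determines the lifts of $e$ and $f$.
\end{proof}

\subsection{Gompf's Conjecture over Finite Rings}

In the next three lemmas, $p$ is a prime and $S=\Z/p^r$.

\begin{lemma}\label{Lem: unit d}
Every CS matrix $X$ in standard form over $S$ is Gompf equivalent to one in standard form whose entry $d$ is a unit.
\end{lemma}

\begin{proof}
Assume that $p$ divides $d$. Then $c(c-1)\neq0$ modulo $p$, by Equ.~\ref{Equ: det 1} and~\ref{Equ: det 2}. By Equ.~\ref{Equ: move}, passing from $X$ to $\Delta X$ adds $c(c-1)$ to $a+ce$, and does not change $c$ or $d$. So we may assume that $a+ce\neq0$ modulo $p$.

For $\lambda\in\overline{\F}_p$, we have modulo $p$
$$X-\lambda I=\begin{pmatrix}-\lambda&a&b\\0&c-\lambda&0\\1&e&f-\lambda\end{pmatrix}.$$
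If $\lambda\neq c$, the last two rows are independent. If $\lambda=c$, the first and last rows have the minor $-(a+ce)\neq0$. So every eigenspace of $X$ modulo $p$ is one dimensional. Hence the minimal polynomial has degree three, and there is a cyclic vector over $\F_p$.

Lift it to $v\in S^3$. Then $v,Xv,X^2v$ is a basis of $S^3$. Choose the unit $u$ so that the ordered basis $(v,\,uX^2v,\,Xv)$ has determinant $1$. In this basis $X$ is in standard form, with $d=u^{-1}$.
\end{proof}

\begin{lemma}\label{Lem: norm}
Every unit of $S$ is the determinant of a matrix over $S$ commuting with $A_0$.
\end{lemma}

\begin{proof}
The first basis vector is cyclic for $A_0$. So $S^3$ is a free module of rank one over $O:=S[A_0]\cong S[x]/(\chi_2)$, and the determinant of an element of $O$ is its norm.

The discriminant of $\chi_2=x^3-2x^2+x-1$ is $-23$. So $\chi_2$ is separable modulo every $p\neq23$. Modulo $23$ it equals $(x-8)^2(x-9)$. In both cases it has an irreducible factor of multiplicity one. By Hensel's lemma, $O=O_1\times O_2$, where $O_1$ is local and unramified over $S$.

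The norm $O_1^\times\to S^\times$ is onto. Indeed, the norm and the trace of an extension of finite fields are onto, and a preimage modulo $p^j$ is corrected modulo $p^{j+1}$ by a factor $1+p^jy$. We take the component in $O_2$ to be $1$.
\end{proof}

\begin{lemma}\label{Lem: local}
Every CS matrix $X$ in standard form over $S$ is Gompf equivalent to $A_0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Lem: unit d}, we assume that $d$ is a unit. The trace of $\Delta^kX$ is $c+f+kd$, so we may also assume that $X$ has trace $2$. Then $X$ and $A_0$ have the same characteristic polynomial $\chi_2$. The first basis vector is cyclic for both, since their entries $d$ are units. So $gXg^{-1}=A_0$ for some $g\in\GL_3(S)$. By Lemma~\ref{Lem: norm}, we multiply $g$ on the left by a matrix commuting with $A_0$ to obtain $\det g=1$.
\end{proof}

\begin{theorem}\label{Thm: Gompf mod N}
For every $N\geq1$, the reduction modulo $N$ of every CS matrix over $\Z$ is Gompf equivalent to $A_0$.
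\end{theorem}

\begin{proof}
By Theorem~\ref{Thm: standard form}, we start with a matrix in standard form. Decompose $\Z/N$ into its factors $\Z/p^r$, and apply Lemma~\ref{Lem: local} to one factor at a time. In the other factors we conjugate by $I$ and take $k\equiv0$. Those components stay in standard form throughout. So each move in the chosen factor is a move over $\Z/N$.
\end{proof}

\begin{remark}
The first move in Lemma~\ref{Lem: unit d} is needed. The CS matrix
$$\begin{pmatrix}0&7&24\\0&2&7\\1&0&25\end{pmatrix}$$
has a two dimensional eigenspace modulo $7$, for the eigenvalue $2$. So $7$ divides $d$ in every standard form conjugate to it. After one multiplication by $\Delta$, we have $a+ce=9$, and the matrix is cyclic modulo $7$.
\end{remark}

\section{Cappell--Shaneson Spheres}\label{Sec: Spheres}

\subsection{Open Books}

\begin{notation}
Let $\Gamma$ be the preimage of $\SL_3(\Z)$ in the universal cover of $\GL_3^+(\R)$. An element $g\in\Gamma$ is a matrix $A\in\SL_3(\Z)$ with a homotopy class of paths from $I$ to $A$. The group $\Gamma$ is a central extension of $\SL_3(\Z)$ by $\{1,z\}\cong\Z/2$. In particular, it is finitely generated.
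\end{notation}

\begin{definition}
Suppose $g\in\Gamma$ lies over $A$. Let $T_A$ be the mapping torus of $A$ acting on $T^3=\R^3/\Z^3$.The origin of $T^3$ sweeps out a circle in $T_A$, and the path defines a framing of this circle. We denote by $\Sigma(g)$ the result of surgery on the framed circle.
\end{definition}

The two lifts $g$ and $zg$ of $A$ give the two framings. When $A$ is a CS matrix, $\Sigma(g)$ and $\Sigma(zg)$ are homotopy spheres \cite{CS76}. They are the Cappell--Shaneson spheres of $A$. Conjugate matrices have the same pair of spheres, since a conjugating matrix identifies the two mapping tori and their circles.

\begin{lemma}\label{Lem: orientation}
Every $\Sigma(g)$ has an orientation reversing diffeomorphism onto itself.
\end{lemma}

\begin{proof}
The matrix $-I$ commutes with $A$ and with every matrix on the path. So it induces an orientation reversing diffeomorphism of $T_A$, which acts on the framed neighbourhood $D^3\times S^1$ of the circle by $(x,t)\mapsto(-x,t)$. The restriction to $S^2\times S^1$ extends over $S^2\times D^2$.
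\end{proof}

Therefore we may ignore orientations in the following two results. The first is due to Gompf \cite[\S3]{Gom10}. The second is due to Akbulut and Kirby and to Gompf \cite{AK79,AK85,Gom91}; another proof is given in \cite{Gom10}.

\begin{theorem}\label{Thm: Gompf move}
Suppose $A$ is a CS matrix over $\Z$ in standard form, and $k\in\Z$. Then $A$ and $\Delta^kA$ have the same unordered pair of Cappell--Shaneson spheres, up to diffeomorphism.
\end{theorem}

\begin{theorem}\label{Thm: A0}
Both Cappell--Shaneson spheres of $A_0$ are diffeomorphic to $S^4$.
\end{theorem}

The fibre $T^3$ of the mapping torus does not survive the surgery. However, its punctured double does, and it is the same 3-manifold for all $g$.

\begin{proposition}\label{Prop: splitting}
There are a filling $W$ of $Y=T^3\#T^3$ and a homomorphism $\Gamma\to\Mod(Y)$, such that
$$\Sigma(g)\cong gW\cup_Y\overline{W},\quad\text{for all }g\in\Gamma.$$
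\end{proposition}

\begin{proof}
Let $D$ be a small disc around the origin of $T^3$, and let $P=T^3\setminus\mathring{D}$. Consider the pairs consisting of a diffeomorphism of $T^3$ fixing the origin and a path in $\GL_3^+(\R)$ from $I$ to its derivative there. They form a topological group $\mathcal{G}$ under pointwise multiplication. By the uniqueness of tubular neighbourhoods, the diffeomorphisms which are the identity on $D$, with constant paths, form a subgroup with the same group of components. So the natural homomorphism $\Gamma\to\pi_0(\mathcal{G})$ assigns to $g$ an isotopy class $\phi_g$ of diffeomorphisms of $P$ relative to the boundary.

Under this isotopy the framing of the circle becomes the product framing. So $\Sigma(g)$ is the union of the mapping torus of $\phi_g$ and $S^2\times D^2$. In other words, it is the open book with page $P$ and monodromy $\phi_g$.

Cut the open book along two opposite pages. After rounding corners, each half is $W=P\times[0,1]$. Its boundary is the double of $P$, which is $T^3\#T^3$. The halves are glued by $\phi_g$ on one copy of $P$ and by the identity on the other. This defines the homomorphism. The two conventions for the direction of a mapping torus give diffeomorphic manifolds, and the orientation does not matter by Lemma~\ref{Lem: orientation}.
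\end{proof}

\subsection{Values of Finite Rank Invariants}

We use the congruence subgroup property, proved by Bass, Lazard and Serre \cite{BLS64} and by Mennicke \cite{Men65}: every subgroup of finite index in $\SL_3(\Z)$ contains the kernel of $\SL_3(\Z)\to\SL_3(\Z/N)$, for some $N$. We also use the elementary fact that this reduction map is onto.

\begin{theorem}\label{Thm: CS}
Suppose the invariant $Z$ has finite rank along $T^3\#T^3$. Then $Z(\Sigma)=Z(S^4)$ for every Cappell--Shaneson sphere $\Sigma$.
\end{theorem}

\begin{proof}
Put $h(g):=Z(\Sigma(g))$. By Proposition~\ref{Prop: splitting}, $h(g)=\langle gW,W\rangle$. Suppose $g_0$ lies over a CS matrix $A$ and $h(g_0)\neq Z(S^4)$. Take $g_1$ over $A_0$. Then $h(g_1)=Z(S^4)$ by Theorem~\ref{Thm: A0}. Take $\pi$ and $\Lambda$ as in Lemma~\ref{Lem: finite quotient}. For $B\in\SL_3(\Z)$ with lifts $g$ and $zg$, define the set
$$\mathcal{S}(B):=\{\pi(h(g)),\ \pi(h(zg))\}.$$

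Firstly, $\mathcal{S}(B)$ depends only on $B$ modulo some integer $N$. Indeed, the image of $\Lambda$ in $\SL_3(\Z)$ has finite index, so it contains the congruence kernel of some level $N$. If $B'\equiv B$ modulo $N$, then $B'$ has a lift in $g\Lambda$, and its other lift is in $zg\Lambda$. So $\mathcal{S}(B')=\mathcal{S}(B)$. From now on we regard $\mathcal{S}$ as a function on $\SL_3(\Z/N)$.

Secondly, $\mathcal{S}$ is invariant under conjugation in $\SL_3(\Z/N)$. Both matrices involved lift to $\SL_3(\Z)$, and conjugate integer matrices give the same pair of manifolds.

Thirdly, $\mathcal{S}(\Delta^kX)=\mathcal{S}(X)$ for every CS matrix $X$ in standard form over $\Z/N$. We lift $X$ by Lemma~\ref{Lem: lift}, and apply Theorem~\ref{Thm: Gompf move} to the lift.

So $\mathcal{S}$ is invariant under Gompf equivalence over $\Z/N$. By Theorems~\ref{Thm: Gompf mod N} and~\ref{Thm: A0},
$$\mathcal{S}(A)=\mathcal{S}(A_0)=\{\pi(Z(S^4))\}.$$
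Thus $\pi(h(g_0))=\pi(h(g_1))$, contrary to the choice of $\pi$.
\end{proof}

\section{Surgery on Circles}\label{Sec: Circles}

\subsection{Andrews--Curtis Moves}

\begin{definition}
Suppose $G$ is a group. The AC moves on $G^k$ are: permuting the entries; inverting an entry; conjugating an entry by an element of $G$; and multiplying an entry by a different entry. Two tuples are AC equivalent, if they are connected by these moves.
\end{definition}

The following is Theorem 1.1 of Borovik, Lubotzky and Myasnikov \cite{BLM05}.

\begin{theorem}\label{Thm: BLM}
Suppose $G$ is a finite group and $k\geq2$. Two $k$-tuples which normally generate $G$ are AC equivalent, if and only if their images in $G/[G,G]$ are AC equivalent.
\end{theorem}

Suppose $M$ is a closed connected 4-manifold with a fixed spin structure. An embedded circle in $M$ has two homotopy classes of framings. For exactly one of them, the spin structure extends over the trace of the surgery. We call it the spin framing.

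\begin{notation}
For $\gamma\in\pi_1(M)^k$, represent the entries by disjoint embedded circles. We denote by $M(\gamma)$ the result of surgery on them with the spin framings.
\end{notation}

Homotopic families of disjoint circles in a 4-manifold are isotopic, and an isotopy preserves spin framings. So $M(\gamma)$ is well defined up to orientation preserving diffeomorphism.

\begin{lemma}\label{Lem: AC moves}
The manifold $M(\gamma)$ is unchanged by AC moves on $\gamma$. It is also unchanged when we replace $M$ by $M\#(S^1\times S^3)$, with either extension of the spin structure, and add the class of $S^1\times\{\mathrm{pt}\}$ to $\gamma$.
\end{lemma}

\begin{proof}
The first three moves do not change the unoriented circles up to isotopy. The last is a slide of one 2-handle over another in the trace of the surgery. The trace is unchanged and still spin, so the new attaching circle has its spin framing. For the second statement, surgery on $S^1\times\{\mathrm{pt}\}\subset S^1\times S^3$ gives $S^4$ with either framing.
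\end{proof}

\subsection{Circles as Gluing Maps}

We now express a change of the circles as a change of the gluing map along one fixed 3-manifold.

\begin{notation}
Take an embedded 1-handlebody $H\subset M$, a boundary connected sum of $m$ copies of $S^1\times D^3$, such that $F:=\pi_1(H)$ maps onto $\pi_1(M)$. The group $F$ is free on generators $a_1,\ldots,a_m$. For $w\in F^k$, we write $M(w)$ for the surgery on its image in $\pi_1(M)^k$.
\end{notation}

\begin{proposition}\label{Prop: circles splitting}
There are two fillings $W,W'$ of $Y=\#^{m+k}(S^1\times S^2)$ and homomorphisms $\phi_1,\ldots,\phi_k:F\to\Mod(Y)$, such that for all $w\in F^k$,
$$M(w)\cong\big(\phi_1(w_1)\cdots\phi_k(w_k)W\big)\cup_Y\overline{W'}.$$
\end{proposition}

\begin{proof}
Let $M'=M\#^k(S^1\times S^3)$, with a spin structure extending that of $M$. Enlarge $H$ to a 1-handlebody $H'\subset M'$ by adding one handle for each new summand. Then $\pi_1(H')$ is free on $a_1,\ldots,a_m,x_1,\ldots,x_k$, where $x_i$ is the class of the $i^{th}$ new circle factor. Put $Y=\partial H'$. The inclusion induces an isomorphism $\pi_1(Y)\cong\pi_1(H')$.

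Sliding a foot of the handle $x_i$ over the handle $a_j$ gives an orientation preserving diffeomorphism of $H'$ which fixes the base point, sends $x_i$ to $x_ia_j$, and fixes the other generators. Twisting a 1-handle by the non-trivial loop in $SO(3)$ acts trivially on $\pi_1(H')$, and these twists act transitively on the spin structures of $H'$. Composing with such twists, we obtain a diffeomorphism $\phi_i(a_j)$ with the same action on $\pi_1(H')$ which preserves the spin structure. Since $F$ is free, this defines a homomorphism $\phi_i$ from $F$ to the diffeomorphisms of $H'$. We use the same symbol for the restriction to $Y$. The product $\phi_w:=\phi_1(w_1)\cdots\phi_k(w_k)$ sends each $x_i$ to $x_iw_i$.

Let $W$ be the result of surgery on $H'$ along circles representing $x_1,\ldots,x_k$. Let $\overline{W'}$ be the result of surgery on $M'\setminus\mathring{H}'$ along circles in a collar of $Y$ representing $x_1,\ldots,x_k$. We use the spin framings in both cases.

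The gluing map $\phi_w$ extends over $H'$ and preserves its spin structure. So the glued manifold is
$$M'(x_1w_1,\ldots,x_kw_k,\,x_1,\ldots,x_k).$$
By Lemma~\ref{Lem: AC moves}, this is $M'(w_1,\ldots,w_k,x_1,\ldots,x_k)\cong M(w)$.
\end{proof}

\begin{theorem}\label{Thm: circles}
Suppose the invariant $Z$ has finite rank along all connected sums of copies of $S^1\times S^2$. Suppose $M$ is a closed connected spin 4-manifold, and each of $\gamma,\gamma'\in\pi_1(M)^k$ normally generates $\pi_1(M)$. If their images in $H_1(M;\Z)^k$ lie in the same orbit of $\GL_k(\Z)$, then
$$Z(M(\gamma))=Z(M(\gamma')).$$
\end{theorem}

\begin{proof}
By Lemma~\ref{Lem: AC moves}, we may assume that $k\geq2$. The AC moves induce generators of $\GL_k(\Z)$ on homology. So we may also assume that $\gamma$ and $\gamma'$ have the same image in $H_1(M;\Z)^k$. Lift them to $u,u'\in F^k$.

Suppose $Z(M(u))\neq Z(M(u'))$. The homomorphisms $\phi_i$ of Proposition~\ref{Prop: circles splitting} define a homomorphism to $\Mod(Y)$ from the free product of $k$ copies of $F$. We apply Lemma~\ref{Lem: finite quotient} to this finitely generated group and obtain $\pi$ and $\Lambda$. The function
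$$\Theta(w):=\pi(Z(M(w))),\quad w\in F^k,$$
satisfies $\Theta(u)\neq\Theta(u')$.

Let $L\subseteq F$ consist of the elements whose $k$ copies all lie in $\Lambda$. It is a normal subgroup of finite index, and $\Theta$ is unchanged when an entry is multiplied by an element of $L$. Let $K$ be the kernel of $F\to\pi_1(M)$. Multiplying an entry by an element of $K$ does not change $M(w)$. So $\Theta$ descends to $G^k$, where $G=F/KL$ is a finite quotient of $\pi_1(M)$.

Every AC move on $G^k$ lifts to one on $F^k$. By Lemma~\ref{Lem: AC moves}, $\Theta$ is invariant under these moves. The images of $u$ and $u'$ normally generate $G$, and they agree in $G/[G,G]$. By Theorem~\ref{Thm: BLM}, they are AC equivalent. So $\Theta(u)=\Theta(u')$, a contradiction.
\end{proof}

\subsection{Examples}

\begin{corollary}\label{Cor: examples}
Suppose $Z$ has finite rank. Then $Z(\Sigma)=Z(S^4)$ for each of the following homotopy spheres $\Sigma$:
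\begin{enumerate}
\item the boundary of a contractible 5-manifold with handles of index at most two;
\item the double of a contractible 4-manifold with handles of index at most two, when this double is formed by the identity of the boundary;
\item the result of surgery on any framed circle which normally generates $\pi_1(M)$, where $M$ is obtained by surgery on a 2-knot in $S^4$;
\item the result of surgery on any framed circle which normally generates $\pi_1(T_A)$, for a CS matrix $A$, with $Z$ evaluated on either orientation.
\end{enumerate}
In case (3), the circle is given the spin framing for the spin structure of $M$ induced from $S^4$.
\end{corollary}

\begin{proof}
(1) We may assume that there is one 0-handle. Then there are $k$ handles of index one and $k$ of index two. The 5-manifold is spin. So $\Sigma=M(\gamma)$ for a spin structure on $M=\#^k(S^1\times S^3)$ and a tuple $\gamma$ normally generating the free group. Its image is a basis of $H_1(M;\Z)$. The standard generators $\gamma'$ give $M(\gamma')=S^4$, and Theorem~\ref{Thm: circles} applies.

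(2) The double of $C$ is the boundary of $C\times[0,1]$, so this follows from (1).

(3) The spin structure of $S^4$ extends over the trace of the surgery on the 2-knot, and $M(\mu)=S^4$ for the meridian $\mu$. We have $H_1(M;\Z)=\Z$, so a normal generator is homologous to $\mu^{\pm1}$. We apply Theorem~\ref{Thm: circles} with $k=1$.

(4) The manifold $T_A$ is spin, and $H_1(T_A;\Z)=\Z$ because $A-I$ is invertible over $\Z$. The circle generates $H_1$, so each of its framings is the spin framing for one of the two spin structures. By Theorem~\ref{Thm: circles}, we may replace it by the circle through the origin. Then we apply Theorem~\ref{Thm: CS}.
\end{proof}

Case (1) consists of the spheres of balanced presentations of the trivial group. It needs no assumption on the Andrews--Curtis conjecture. Case (2) includes $\Sigma\#\overline{\Sigma}$ whenever the homotopy ball $\Sigma\setminus\mathring{D}^4$ has a handle decomposition without handles of index three or four. Homotopy spheres obtained by changing the circle, as in (3) and (4), were studied by Plotnick \cite{Plo84}.

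\section{Topological Quantum Field Theory}\label{Sec: TQFT}

\subsection{Connected Sums}

\begin{theorem}\label{Thm: TQFT}
Suppose $\TQ$ is a 4-dimensional TQFT as in Proposition~\ref{Prop: TQFT finite rank}. Suppose $\Sigma$ is a connected sum of Cappell--Shaneson spheres and of spheres listed in Corollary~\ref{Cor: examples}. Then
$$\TQ(C\#\Sigma)=\TQ(C)$$
for every non-empty cobordism $C$. In particular, $\TQ(\Sigma)=\TQ(S^4)$.
\end{theorem}

\begin{proof}
It is enough to treat one summand. By Proposition~\ref{Prop: TQFT finite rank}, Theorem~\ref{Thm: CS} and Corollary~\ref{Cor: examples}, we have
$$\TQ(\Sigma\setminus\mathring{D}^4)=\TQ(D^4)\in\Hom(\mathbf{1},\TQ(S^3)).$$
The cobordisms $C\#\Sigma$ and $C$ are obtained by gluing these two manifolds to $C\setminus\mathring{D}^4$.
\end{proof}

The theorem applies to vector spaces and super vector spaces over any field, where finite dimensionality follows from duality. It also applies to tensor categories with finite dimensional morphism spaces, and to finitely generated modules or perfect complexes over a Noetherian ring.

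\begin{remark}
Theorems~\ref{Thm: CS} and~\ref{Thm: circles} use neither multiplicativity nor disconnected 3-manifolds. So they also apply to invariants which are not part of a full TQFT, provided they can be computed by gluing along a connected 3-manifold in a finite dimensional space. Any invariant which shows that a Cappell--Shaneson sphere is exotic must have infinite rank along $T^3\#T^3$.
\end{remark}

\subsection{Conjecture}

Our method does not reach a general Gluck twist. In the notation of \S\ref{Sec: Circles}, the Gluck twist keeps the circle and changes the spin structure of $M$, whereas Theorem~\ref{Thm: circles} keeps the spin structure and changes the circle. We expect that the conclusion still holds.

\begin{conjecture}
Suppose $Z$ is an invariant of finite rank. Then $Z(\Sigma)=Z(S^4)$ for every smooth homotopy 4-sphere $\Sigma$.
\end{conjecture}

This would follow from the smooth 4-dimensional Poincar\'e conjecture. We have proved it only for the spheres in Theorem~\ref{Thm: CS} and Corollary~\ref{Cor: examples}, and for TQFT also for their connected sums.

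\end{document}
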